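# An Efficient Approximation Scheme for Stochastic Evaluation of Linear Threshold Functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deshpande, Hellerstein and Kletenik gave a 3-approximation for evaluating a linear threshold function on independent random bits at minimum expected testing cost. We give a deterministic $(1+\varepsilon)$-approximation whose running time is $f(\varepsilon)$ times a fixed polynomial in the input length. Weights, costs and probabilities are arbitrary, the threshold is not relaxed, and the answer is always correct. The result extends to weighted stochastic score classification with any fixed number of classes.

## 1. Introduction

Each item $i\in N=\{1,\dots,n\}$ has an integer weight $a_i$, a rational cost $c_i\ge0$ and a hidden bit $x_i$. The bits are independent, with given rational probabilities $p_i=\Pr[x_i=1]\in(0,1)$. Testing $i$ costs $c_i$ and reveals $x_i$.

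Given integers $\theta_1,\dots,\theta_B$, a *strategy* tests items adaptively until the outcomes determine, for every $j$, whether $\sum_i a_ix_i\ge\theta_j$. Let OPT be the minimum expected cost of a strategy. For $B=1$ this is Stochastic Boolean Function Evaluation for linear threshold functions. For general $B$ it is weighted stochastic score classification with $B+1$ classes.

### Previous results

- For $B=1$ the problem is NP-hard [3], although the unit-weight case can be solved exactly [1]. Deshpande, Hellerstein and Kletenik [5] gave a **3-approximation**. To our knowledge this factor has not been improved.
- For general $B$, Gkenosis et al. [10] obtained factors $3B$ and $O(\log\sum_i|a_i|)$. Ghuge, Gupta and Nagarajan [9] obtained a constant independent of $B$. For unit weights, Plank and Schewior [15] obtained $3+2\sqrt2$.
- Known approximation schemes address different problems. The adaptive knapsack and target schemes of [2, 8, 12] relax the capacity or target, which here would give wrong answers. The schemes of [4, 13] optimize over non-adaptive solutions, and [13] assumes unit weights and costs.

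### New result

**Theorem 1.** There is a deterministic algorithm that, given an instance $I$ and $\varepsilon>0$, executes a strategy of expected cost at most $(1+\varepsilon)\,\mathrm{OPT}$. On every $x$ its total running time is at most $f(\varepsilon,B)\,|I|^{O(1)}$. Here $f$ is computable, $|I|$ is the binary encoding length, and the exponent is an absolute constant.

For $B=1$ this replaces the factor 3 of [5] by $1+\varepsilon$.

### Outline and credits

We first truncate costs at a fixed horizon. We then construct a bounded number of disjoint sets of items, called *chunks*, and show that little is lost by testing only whole chunks (Sections 3–5). To show this, we run an optimal policy on a fictitious input $y$, generated online from the real input $x$. The fictitious and real weights differ slightly. A cheap final round of tests compensates for part of the difference, and the remainder is unlikely to straddle a threshold. Section 6 optimizes over the chunks, and Section 7 removes the truncation.

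Several ingredients adapt known ideas:

- grouping by weight rank instead of rounding weights [7];
- testing in blocks, and Poisson approximation [2, 12];
- splitting a weighted sum at a critical scale [16, 4], with related critical scales in [11, 9];
- widely spaced geometric phases [17].

## 2. Preliminaries

Complement the bits of negative weight, adjusting the thresholds. Delete the items of weight zero, and test the items of cost zero. We may then assume $a_i\ge1$ and $c_i>0$. Write $c(S)=\sum_{i\in S}c_i$, and use the same notation for other item parameters. For a *side* $b\in\{0,1\}$ put
$$Y_b(S,x)=\sum_{i\in S:\ x_i=b}a_i .$$

The *targets* of side 1 are the numbers $\theta_j$, and those of side 0 are the numbers $a(N)-\theta_j+1$. The pair $(S,x)$ *reaches* a target $\theta$ of side $b$ if $Y_b(S,x)\ge\theta$. Testing $S$ determines the answer exactly when, for each $j$, one of the two targets associated with $j$ is reached. We then call $(S,x)$ *decisive*. In particular:

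> $(*)$ If $(S,y)$ is decisive and $(S',x)$ reaches every target that $(S,y)$ reaches, then $(S',x)$ is decisive.

A *policy* tests adaptively and may stop at any time. Suppose it stops after testing $S$. Its *loss* at horizon $H$ is $\min(c(S),H)$ if $(S,x)$ is decisive, and $H$ otherwise. Let $F(H)$ be the minimum expected loss. Some optimal policy never spends more than $H$. Also, $F(H)\le\mathbb E\min(C,H)$ whenever $C$ is the cost of a strategy.

**Theorem 2.** Given rational $H,\delta>0$, one can deterministically compute:

- a policy that never spends more than $H$ and has expected loss at most $F(H)+\delta H$;
- a number $\hat F(H)$ with $|\hat F(H)-F(H)|\le\delta H$.

The running time is a computable function of $(\delta,B)$ times a fixed polynomial in the input length.

Besides the inequalities of Chebyshev and Doob, we use two classical facts.

**Kolmogorov–Rogozin inequality** [14, Ch. III]. Let $\operatorname{conc}(X,\lambda)=\sup_t\Pr[t\le X\le t+\lambda]$. There is an absolute integer constant $C_0\ge1$ such that, for independent $X_i$ and $0<\lambda_i\le\lambda$,
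$$\operatorname{conc}\Big(\sum_iX_i,\lambda\Big)\le C_0\lambda\Big(\sum_i\lambda_i^2\big(1-\operatorname{conc}(X_i,\lambda_i)\big)\Big)^{-1/2}.$$

**Skorokhod embedding** [6]. Let $W$ be a Brownian motion started at 0, with variance $\lambda$ per unit time. Let $T$ be its exit time from $(-pw,(1-p)w)$. It exits at the top with probability $p$, and
$$\mathbb ET=p(1-p)w^2/\lambda,\qquad \mathbb ET^2\le4\,\mathbb EW_T^4/\lambda^2 .$$

For jointly distributed random variables define
$$\operatorname{gap}(U,V)=\sup_t\Pr[V<t\le U].$$
A union bound gives $\operatorname{gap}(U,V)\le\operatorname{gap}(U,Z)+\operatorname{gap}(Z,V)$. If $Z$ is independent of $(U,V)$, conditioning on $Z$ gives $\operatorname{gap}(U+Z,V+Z)\le\operatorname{gap}(U,V)$. Hence, for independent pairs $(U_k,V_k)$,
$$\operatorname{gap}\Big(\sum_k U_k,\sum_k V_k\Big)\le\sum_k\operatorname{gap}(U_k,V_k).\tag{1}$$

## 3. Constructing the chunks

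In Sections 3–6 we scale costs so that $H=1$. We ignore items of cost above 1, leaving the targets unchanged. We assume that $1/\delta\ge20$ is an integer. The notation $O(\cdot)$ hides only absolute constants.

**Proposition 3.** Within the time bound of Theorem 2, one can compute at most $D=D(\delta,B)$ disjoint chunks such that some policy testing only whole chunks has expected loss at most $F(1)+O(\delta)$.

This section gives the construction. Sections 4 and 5 prove the guarantee.

### 3.1 Types

Let $p_i^b=\Pr[x_i=b]$ and $r_i=\min(p_i^0,p_i^1)$. The *rare value* of $i$ is the $b$ attaining this minimum, with ties resolved as 1. Put
$$\eta=\frac\delta8,\quad G=\frac1\delta+1,\quad K=\frac G{\delta\eta^2},\quad n_0=\Big(\big(\tfrac1\eta+2\big)^G+\tfrac K\delta\Big)^2,\quad\gamma=\frac{\delta}{n_0(K+2)^2}.$$

An item is *small* if $c_i\le\gamma$, and *big* otherwise. It is *$b$-dense* if it is small and $p_i^b\ge Kc_i$. Otherwise it is *$b$-sparse*. Since $K\le1/\gamma$,
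$$p_i^b\le c_i/\gamma\quad\text{for every $b$-sparse item.}\tag{2}$$
Since $K\gamma\le1/4$, a small $b$-sparse item has rare value $b$ and is $(1-b)$-dense.

List the $b$-dense items in nonincreasing order of their *density* $d_i^b=p_i^ba_i/c_i$. These items satisfy $a_i\le d_i^b/K$. For $g=1,\dots,G$ define:

- $P_g^b$, the shortest prefix of cost at least $g\delta$, or the whole list if there is no such prefix;
- $O_g^b$, the rest of the list;
- $\rho_g^b$, the largest density in $O_g^b$, or 0 if $O_g^b$ is empty.

Each small item receives one label for each side $b$.

- If it is $b$-sparse, the label is $\lfloor p_i^b/(\delta c_i)\rfloor$.
- If it is $b$-dense, the label is a vector indexed by $g$. Entry $g$ is "in" if $i\in P_g^b$, and $\lfloor d_i^b/(\eta\rho_g^b)\rfloor$ otherwise.

Small items with the same pair of labels form a *small type*. There are at most $n_0$ small types. Each $P_g^b$ and each $O_g^b$ is a union of small types.

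Big items with the same pair $(\lfloor c_i/(\delta\gamma)\rfloor,\lfloor p_i/(\delta\gamma)\rfloor)$ form a *big type*. Within a big type,
$$|c_i-c_{i'}|\le\delta c_i,\qquad|p_i-p_{i'}|\le\delta c_i.\tag{3}$$

### 3.2 Layers

Sort each type by nonincreasing weight. Cut it greedily into consecutive *layers* of cost in $[2,3)$, except that the last layer may be cheaper. *Keep* the first $L=1/(\delta\gamma)$ layers of each type, and call a type *long* if it has more than $L$ layers. The number of kept layers is at most
$$M=L\big(n_0+(L+1)^2\big).$$
Since $c(P_g^b)\le G\delta+\gamma<2$, every type contained in a prefix $P_g^b$ is a single layer.

### 3.3 Bags and chunks

Define the following constants in order. They depend only on $\delta$ and $B$.
$$\beta=\frac{\delta}{BG(1/\eta+1)\,M\,3^{3M/\gamma}},$$
$$A_1=(2C_0/\beta)^2,\quad\Lambda_1=8A_1/\beta,\quad n_1=\Lambda_1/\beta+1,\quad\xi=\beta/n_1^4,\quad\kappa=\beta\xi,$$
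$$A_2=4A_1/\kappa^2,\quad\Lambda_2=2A_2/\beta,\quad\mu=\frac{\beta}{A_2+2},\quad n_2=\Big(\frac{A_2}\mu+2\Big)\Big(\frac{\Lambda_2}\beta+1\Big),$$
$$\gamma'=\min\Big\{\frac\mu{\Lambda_2},\ \frac\beta{(\Lambda_2+2)^2},\ \frac\beta{2(n_1+n_2)}\Big\}.$$
Note that $\beta M\le\delta$, that $2\gamma'\le\beta\le\gamma$, and that $A_1\ge3/\gamma$.

Fix a kept layer $Q$, and let $\psi(s)=\sum_{i\in Q}r_i\min(1,a_i^2/s^2)$. Its *scale* $s=s_Q$ is defined as follows.

- If $r(Q)=\psi(1)\le A_1$, put $s=0$. By (2), this holds whenever $Q$ is sparse for some side.
- Otherwise let $s$ be the largest power of two with $\psi(s)>A_1$. Then $\psi(s)\le4\psi(2s)\le4A_1$.

In both cases,
$$\operatorname{gap}\big(Y_b(Q,x)+s,\ Y_b(Q,x)\big)\le\beta.\tag{4}$$
This is trivial for $s=0$. For $s>0$, apply Kolmogorov–Rogozin with $\lambda=s$ and $\lambda_i=\min(a_i,s)/2$, which gives the bound $2C_0/\sqrt{\psi(s)}\le\beta$.

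The *tail* of $Q$ consists of the items with $a_i\le\kappa s$, and the *head* is the rest. For tail items put $v_i=p_i(1-p_i)a_i^2/s^2$. The choice of $s$ gives
$$v(\text{tail})\le4A_1,\qquad r(\text{head})\le A_2.$$

Partition $Q$ in five steps.

1. Tail items with $v_i>\Lambda_1c_i$ and head items with $r_i>\Lambda_2c_i$ together form one chunk. Its cost is at most $\beta$.
2. Each remaining item with $c_i>\gamma'$ is a chunk by itself. The chunks of steps 1 and 2 are called *direct*.
3. Group the remaining tail items by $\lfloor v_i/(\beta c_i)\rfloor$. This gives at most $n_1$ *Brownian bags*.
4. The remaining head items have $r_i\le\Lambda_2\gamma'\le\mu$. For each rare value separately, sort them by weight and cut them into consecutive *runs* whose total $r$-value lies in $[\mu,2\mu)$. The last run may be smaller. Split each run by $\lfloor r_i/(\beta c_i)\rfloor$. This gives at most $n_2$ *Poisson bags*.
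5. Cut each bag into chunks of cost in $[\gamma',2\gamma')$. The last chunk may be cheaper.

Over all kept layers there are at most $D=M(3/\gamma'+n_1+n_2+1)$ chunks. Chunks of small types cost at most $\gamma$, and chunks of big types are singletons. The construction uses only sorting, rational arithmetic and a search over polynomially many powers of two.

## 4. Small errors rarely cross a target

For an item $i$ in a Poisson bag, let $u_i^b=a_i$ if its rare value is $b$, and $u_i^b=-a_i$ otherwise. This is the change in $Y_b$ when $i$ switches to its rare value. Let $\bar u_i^b$ be the maximum of $u_{i'}^b$ over the run containing $i$, and put $e_i^b=\bar u_i^b-u_i^b\ge0$. For all other items put $e_i^b=0$.

For a kept layer $Q$ define the upper envelope
$$\bar Y_b(Q,x)=Y_b(Q,x)+s_Q+\sum_{i\in Q:\ x_i\text{ rare}}e_i^b .$$
Extend $\bar Y_b$ additively to unions of kept layers.

**Lemma 4.** Let $i$ range over the items in the Poisson bags of $Q$, and let the $z_i$ be independent Bernoulli variables with means $q_i\le r_i$. Then
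$$\operatorname{gap}\Big(\sum_i\bar u_i^bz_i,\ \sum_iu_i^bz_i\Big)\le\beta .$$
Moreover, $\operatorname{gap}(\bar Y_b(Q,x),Y_b(Q,x))\le2\beta$.

*Proof.* Assume $q=\sum_i q_i>0$. Replace the $z_i$ by independent Poisson variables with the same means. This changes their joint law by at most $\sum_i q_i^2\le\mu A_2$ in total variation.

The pair of sums is now a sum of $\mathrm{Poisson}(q)$ many independent copies of $(\bar u_i^b,u_i^b)$, where $i$ is drawn with probability $q_i/q$. The intervals $(\min u^b,\max u^b]$ of distinct runs are disjoint. So for each $t$, all items with $u_i^b<t\le\bar u_i^b$ lie in one run, and one copy has gap at most $2\mu/q$.

Condition on the number of copies and apply (1). The Poisson sums have gap at most $2\mu$, so the original sums have gap at most $\mu(A_2+2)=\beta$.

Taking $q_i=r_i$ and adding the independent contributions of the other items gives $\operatorname{gap}(\bar Y_b,Y_b+s_Q)\le\beta$. The last claim now follows from (4). ∎

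Call $x$ *fragile* if there exist

- a side $b$, a target $\theta$ of that side, and an index $g$,
- a number $t=j\eta\rho_g^b$, where $j$ is an integer with $-3\le j\le1/\eta-3$, and
- a set $J$ of kept $b$-sparse items with $x_i=b$ for all $i\in J$,

such that
$$Y_b(P_g^b,x)+a(J)+t\ <\ \theta\ \le\ \bar Y_b(P_g^b,x)+a(J)+e^b(J)+t.\tag{5}$$
This definition does not refer to any policy.

**Lemma 5.** $\Pr[x\text{ is fragile}]\le4\delta$.

*Proof.* Fix one of the at most $2BG(1/\eta+1)$ choices of $(b,\theta,g,t)$. For fixed $J$, condition (5) depends only on $b$-dense items. It is therefore independent of the event that $x_i=b$ throughout $J$. A union bound over $J$ gives the bound
$$\sum_J\Big(\prod_{i\in J}p_i^b\Big)\Pr[(5)\text{ holds for }J]=\Big(\prod_i(1+p_i^b)\Big)\Pr[(5)\text{ holds for }\tilde J].$$
Here the product on the right runs over all kept $b$-sparse items. The random set $\tilde J$ is independent of $x$ and contains each such item independently with probability $p_i^b/(1+p_i^b)$.

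By (2), the product is at most $\exp(3M/\gamma)$.

Apart from $t$, the two sides of (5) for $\tilde J$ form a sum of independent pairs, one for each layer involved. By Lemma 4, a layer in $P_g^b$ has gap at most $2\beta$. A $b$-sparse layer has gap at most $\beta$, also by Lemma 4, because the items in its Poisson bags have rare value $b$. By (1), the probability on the right is at most $2\beta M$.

Summing over $(b,\theta,g,t)$ and using the definition of $\beta$ proves the lemma. ∎

## 5. Simulating an optimal policy

Let $\pi$ be a policy of expected loss $F(1)$ that never spends more than 1. We build a randomized policy $\pi'$ that tests only whole chunks. It is needed only for the existence claim in Proposition 3, so it need not be efficient.

By averaging, there is an $\ell\le L$ such that the expected total amount $\pi$ spends on the $\ell$-th layers of all types is at most $1/L=\delta\gamma$. The *pool* of a long type consists of its $\ell$-th and all later layers, whether kept or not. Kept layers outside the pools are *active*.

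Every item thus lies in exactly one pool, active bag or active direct chunk. Every $P_g^b$ is a union of active layers.

Give each active bag a *list* of its items, ordered chunk by chunk. Give each pool a list of the items of its $\ell$-th layer, also ordered chunk by chunk.

### 5.1 Tapes

A *tape* is a random process from which outcomes are read. Reading item $i$ consumes the next segment of the tape and produces a Bernoulli$(p_i)$ bit. The segment ends at a stopping time, so the unread remainder is a fresh, independent tape. We use three kinds.

**Poisson tapes.** Consider items with a common rare value and a common value of $j=\lfloor r_i/(\zeta c_i)\rfloor$, satisfying $r_i\le\Lambda c_i$ and $c_i\le\zeta/(\Lambda+2)^2$. Their tape is a Poisson process of rate $\lambda=(j+2)\zeta\le\Lambda+2$.

Reading $i$ consumes an interval of length $c_i$. The outcome is rare exactly when there is a point in the initial part of length $-\ln(1-r_i)/\lambda$. That part fits inside the interval because
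$$1-e^{-\lambda c_i}\ge\lambda c_i-(\lambda c_i)^2\ge(j+1)\zeta c_i\ge r_i.$$

A reading is *faulty* if the number of points in its interval differs from the indicator of a rare outcome. The number of points is never smaller than the indicator, so
$$\Pr[\text{reading $i$ is faulty}]\le\lambda c_i-r_i\le2\zeta c_i.\tag{6}$$

Each active Poisson bag gets such a tape with $(\zeta,\Lambda)=(\beta,\Lambda_2)$. Each pool of a small type that is sparse for some side gets one with $(\zeta,\Lambda)=(\delta,K)$.

**Brownian tapes.** An active Brownian bag with $j=\lfloor v_i/(\beta c_i)\rfloor$ gets a Brownian motion with variance $\lambda=(j+1)\beta$ per unit time. Thus $\beta\le\lambda\le\beta n_1$.

To read $i$, wait until the motion has moved by $(1-p_i)a_i/s$, giving outcome 1, or by $-p_ia_i/s$, giving outcome 0. Then *skip* a further time $c_i-v_i/\lambda\ge0$.

The length consumed has mean $c_i$ and variance at most $4\kappa^2v_i/\lambda^2\le4\kappa^2c_i/\beta$. The skipped increment has mean zero and variance $\lambda c_i-v_i\le\beta c_i$.

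**Uniform tapes.** The pool of a big type gets a sequence of independent uniform variables on $[0,1]$. Reading $i$ consumes one variable and produces 1 exactly when that variable is at most $p_i$.

Pools that are dense for both sides have no tape.

**Generating the tapes from $x$.** For each item $i$ on the list of a tape, privately sample two segments in advance. They have the law of a reading of $i$ conditioned on outcome 0 and on outcome 1, respectively. Select the segment matching $x_i$. Concatenate the selected segments in list order, and append an independent fresh tape.

By the strong Markov property, the resulting tapes have the laws described above. They are independent of each other and of the bits in active direct chunks. Reading a list in order reproduces $x$ on that list, and we call these the *real readings*. Testing a prefix of the list exposes the corresponding prefix of the tape. Testing the whole list exposes the whole tape.

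### 5.2 The policy $\pi'$

**Stage 1.** Run $\pi$. Answer its query to item $i$ with a bit $y_i$, obtained as follows.

- If $i$ is in an active direct chunk, test that chunk if it is still untested, and put $y_i=x_i$.
- If $i$ is in a pool without a tape, sample $y_i$ privately.
- Otherwise read $i$ from its tape, starting where the previous simulated reading of that tape ended, or at the beginning if there was none. Test the next chunk of the list whenever the reading cannot be completed within the exposed part.

Let $S$ be the set queried by $\pi$, so $c(S)\le1$. For the analysis only, generate $y_i$ for all other items by continuing in a fixed order, without making tests. Each simulated reading is fresh given the earlier simulated readings. Hence $y$ has the same product law as $x$, and $S$ is the set that $\pi$ tests on $y$.

**Stage 2.** In each active bag and each small pool, test further chunks in list order until the amount spent there is at least the cost of the items of $S$ there. Let $S'$ be the set actually tested in Stages 1 and 2.

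The list of a pool costs at least 2, so it never runs out. Indeed, in a small pool we spend at most $1+\gamma$. In a big pool we test one item per query, and so spend at most $1+\delta$ by (3). By construction,
$$c(S'\cap\tau)\ge c(S\cap\tau)\quad\text{for every small type }\tau.\tag{7}$$

**Stage 3.** For each side $b$, let $g(b)$ be the least $g$ such that $c(P_g^b\setminus S)\ge\delta$ or $O_g^b=\emptyset$. It exists because $G\delta=1+\delta$. Test all remaining chunks of $P_{g(b)}^b$.

Minimality of $g(b)$ gives $c(P_{g(b)}^b\setminus S)\le2\delta+\gamma\le3\delta$. By (7), the same bound holds with $S'$ in place of $S$. So Stage 3 costs at most $6\delta$.

### 5.3 Accuracy of the simulation

**Lemma 6.** With probability $1-O(\delta)$, all of the following hold.

1. $c(S')\le c(S)+5\delta$.
2. $Y_b(Q,y)\le\bar Y_b(Q,x)$ for every active layer $Q$ and both sides $b$.
3. For each $b$ there is a set $J\subseteq S'$ of $b$-sparse items, all with $x_i=b$, such that
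$$\sum_{i\in S:\ i\text{ is $b$-sparse},\ y_i=b}a_i\ \le\ a(J)+e^b(J).$$

*Proof.* We first exclude four kinds of bad event.

*(a) Some $i\in S$ lies in an $\ell$-th layer and is $y_i$-sparse.* A query to $i$ yields an outcome for which $i$ is sparse with probability at most $c_i/\gamma$. For big items this is trivial. For small items it follows from (2), since they are sparse for at most one side. By the choice of $\ell$, this event has probability at most $\delta$.

*(b) A Poisson reading is faulty.* In active bags we count all real and all simulated readings. By (6), a fault occurs there with probability at most $12\beta M$.

In small pools we count the simulated readings of items of $S$ and the real readings of items of $S'$. These sets always cost at most $1$ and $1+n_0\gamma\le2$, respectively. In each case the decision to include an item is made independently of the segment its reading uses. By (6), a fault occurs there with probability at most $6\delta$.

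*(c) In a big pool, the $k$-th query of $\pi$ and the $k$-th listed item have different outcomes, for some $k$.* The two readings use the same uniform variable. By (3) and $c(S)\le1$, this event has probability at most $\delta$.

*(d) A Brownian estimate fails.* Fix an active layer. We require the following for both the real and the simulated readings.

- After every reading, the position on each Brownian tape is within $\xi$ of the total cost read from that tape. The difference is a martingale. By Doob's inequality, summed over the bags, this fails with probability at most $12\kappa^2/(\beta\xi^2)=12\beta$.
- The sum of all skipped increments in the layer has absolute value at most $1/4$. Its variance is at most $3\beta$, so this fails with probability at most $48\beta$.
- For each Brownian bag $E$, with motion $W^E$, we have $|W^E_t-W^E_{c(E)}|\le1/(4n_1)$ for all $t\ge0$ with $|t-c(E)|\le\xi$. By Doob's inequality, this fails for some bag with probability at most $n_1\cdot2\cdot\beta n_1\xi\cdot16n_1^2\le32\beta$.

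Summed over the layers, (d) has probability $O(\beta M)=O(\delta)$. Assume from now on that none of (a)–(d) occurs.

*Claim 1.* We bound the excess of the real cost over the simulated cost.

- In big pools it is at most $\delta$ in total, by (3).
- In small pools it is at most $n_0\gamma\le\delta$ in total.
- In the direct chunks of an active layer it is at most $\beta$.
- In a Poisson bag it is at most one chunk, hence at most $2\gamma'$.
- In a Brownian bag it is at most $2\gamma'+2\xi$. Indeed, Stage 1 tests a chunk only when the real tape position is behind the end of a simulated reading, and both positions are within $\xi$ of the respective costs.

Each active layer therefore contributes at most $3\beta$. The total is at most $2\delta+3\beta M\le5\delta$.

*Claim 2.* Direct chunks contribute equally under $x$ and $y$.

In a Poisson bag $E$, the real readings and the complete sequence of simulated readings both cover $[0,c(E)]$. There are no faults, so the Poisson points give a bijection between the $y$-rare items and the $x$-rare items. Matched items $i,i'$ lie in the same run, so $u_i^b\le u_{i'}^b+e_{i'}^b$.

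For $z\in\{x,y\}$, consider $\sum_i(z_i-p_i)a_i/s$ over the items in the Brownian bags of $Q$. It equals the sum of the values of the motions at the final positions, minus the skipped increments. By (d), it is within $1/2$ of $\sum_EW^E_{c(E)}$. Hence the contributions of these bags under $x$ and $y$ differ by at most $s$, on either side.

Adding the three parts proves the claim.

*Claim 3.* We assign distinct partners $i'\in S'$ to the $b$-sparse items $i\in S$ with $y_i=b$. Each partner has the same type as $i$ and satisfies $x_{i'}=b$ and $a_i\le a_{i'}+e_{i'}^b$. Sparse layers have no tail, so there are four cases.

- In an active direct chunk, take $i'=i$.
- In an active Poisson bag, the interval of $i$ contains exactly one point. Let $i'$ be the item whose real interval contains that point. It has been tested, it has rare outcome $b$, and its interval contains no other point. It lies in the same run as $i$, which gives the weight inequality.
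- In a small pool, choose $i'$ in the same way. It lies in layer $\ell$. By (a), $i$ lies in a later layer, so $a_i\le a_{i'}$.
- In a big pool, match the $k$-th query with the $k$-th listed item. The outcomes agree by (c), and $a_i\le a_{i'}$ by (a).

Let $J$ be the set of partners. ∎

The next lemma shows that Stage 3 compensates for the error on dense items outside the prefix.

**Lemma 7.** With probability $1-O(\delta)$, the following holds for both sides $b$. Write $P,O,\rho$ for $P_{g(b)}^b,O_{g(b)}^b,\rho_{g(b)}^b$. There is a number $t=j\eta\rho$, with $j$ an integer and $-3\le j\le1/\eta-3$, such that
$$Y_b(S\cap O,y)-Y_b(P\setminus S,y)\ \le\ t\ \le\ Y_b(S'\cap O,x).$$

*Proof.* Put $m_b(U)=\sum_{i\in U}p_i^ba_i=\sum_{i\in U}d_i^bc_i$. First fix any $b,g$ with $O_g^b\ne\emptyset$. The contribution of an item $i\in O_g^b$ to $Y_b$ has variance at most
$$p_i^ba_i^2=d_i^bc_ia_i\le(\rho_g^b)^2c_i/K.$$
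So $Y_b(S\cap O_g^b,y)-m_b(S\cap O_g^b)$ is the final value of a martingale, with variance at most $(\rho_g^b)^2/K$. Its absolute value exceeds $\eta\rho_g^b$ with probability at most $1/(K\eta^2)=\delta/G$.

The same argument applies to the real tests of Stages 1 and 2, stopped just before their total cost would exceed 2. It gives probability at most $2\delta/G$. When Lemma 6(1) holds, this stopping has no effect. A union bound over all $b,g$ now shows that, with probability $1-O(\delta)$,
$$Y_b(S\cap O,y)\le m_b(S\cap O)+\eta\rho,\qquad Y_b(S'\cap O,x)\ge m_b(S'\cap O)-\eta\rho.\tag{8}$$

If $O=\emptyset$, take $t=0$. Assume that $O\neq\emptyset$. Densities within a type contained in $O$ differ by at most $\eta\rho$. By (7) and $c(S)\le1$,
$$m_b(S'\cap O)\ge m_b(S\cap O)-\eta\rho.\tag{9}$$

Next condition on the queries of $\pi$ and their answers. This fixes $P\setminus S$, which costs at least $\delta$, and $y$ still has its product law on this set. Every item of $P$ has density at least $\rho$, so
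$$Y_b(P\setminus S,y)\ge\rho\sum_{i\in P\setminus S}\frac{c_i}{p_i^b}\mathbf 1[y_i=b].$$
The sum has mean $c(P\setminus S)$ and variance at most $c(P\setminus S)/K$. Hence, except with probability $4/(K\delta)\le\delta$,
$$Y_b(P\setminus S,y)\ge\delta\rho/2=4\eta\rho.\tag{10}$$

Finally let $m=m_b(S\cap O)\in[0,\rho]$, and put $t=\eta\rho\,(\lceil m/(\eta\rho)\rceil-3)$. Then $m-3\eta\rho\le t\le m-2\eta\rho$. The left inequality of the lemma follows from (8) and (10), and the right one from (8) and (9). ∎

### 5.4 Proof of Proposition 3

With probability $1-O(\delta)$, the input $x$ is not fragile and the conclusions of Lemmas 6 and 7 hold. Assume this.

Suppose $(S,y)$ reaches a target $\theta$ of side $b$. Split $S$ into $S\cap P$, $S\cap O$ and its $b$-sparse items, and use $Y_b(S\cap P,y)=Y_b(P,y)-Y_b(P\setminus S,y)$. Lemmas 6 and 7 give
$$\theta\le Y_b(S,y)\le\bar Y_b(P,x)+a(J)+e^b(J)+t.$$
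Since $x$ is not fragile,
$$\theta\le Y_b(P,x)+a(J)+t\le Y_b(P,x)+a(J)+Y_b(S'\cap O,x).$$
The sets $P$, $J$ and $S'\cap O$ are disjoint, and $\pi'$ tests all of them. So $\pi'$ reaches $\theta$ on $x$.

By $(*)$, if $(S,y)$ is decisive then $\pi'$ ends in a decisive state, at cost at most $c(S)+11\delta$. If $(S,y)$ is not decisive, then $\pi$ has loss 1. Losses never exceed 1, so the expected loss of $\pi'$ is at most $F(1)+O(\delta)$. Fixing its private randomness gives a deterministic policy with the same bound. ∎

## 6. Optimizing over chunks: proof of Theorem 2

Let $Z_k$ be the value of $Y_1$ on chunk $k$. The $Z_k$ are independent, but each may take exponentially many values. Choose $\nu$ with $1/\nu$ an integer and
$$3D\nu\,(B\,2^{D+1}+1)\le\delta.$$

**Approximating the laws.** Convolve the items of chunk $k$ one at a time. After each step, round the cumulative distribution function down to multiples of $\nu^2/n$. Each rounded law has at most $n/\nu^2$ atoms. Convolution does not increase the uniform distance between distribution functions. So the final function $\Phi_k$ is uniformly within $\nu^2$ of the distribution function of $Z_k$.

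**Rounding the outcomes.** Consider the quantiles $\min\{z:\Phi_k(z)\ge j\nu\}$ for $j=1,\dots,1/\nu$. Partition the integers into *cells*: each quantile is a singleton cell, and each maximal interval of the remaining integers is a cell. There are at most $3/\nu$ cells.

A cell that is not a quantile has $\Phi_k$-mass at most $\nu$, and hence true probability at most $3\nu$. Let $\tilde Z_k$ be a fixed representative of the cell containing $Z_k$. Then:

- For every $t$, the events $Z_k\ge t$ and $\tilde Z_k\ge t$ differ with probability at most $3\nu$, since at most one cell straddles $t$.
- The cell probabilities given by $\Phi_k$ are within total variation distance $3\nu$ of the true ones.

**The finite problem.** Define a surrogate loss by letting chunk $k$ contribute $\tilde Z_k$ to $Y_1$, and its total weight minus $\tilde Z_k$ to $Y_0$.

Fix a set of chunks and a target, and replace the $Z_k$ by the $\tilde Z_k$ one at a time. Whether the target is reached changes with probability at most $3D\nu$. There are at most $2B\cdot2^D$ pairs of a set and a target. Using the cell probabilities from the $\Phi_k$ changes expected losses by at most a further $3D\nu$. The total error is at most $\delta$.

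Under the surrogate loss, a policy gains nothing from seeing more than the cells, since it could sample the remaining information privately. The surrogate problem with the computed probabilities therefore has at most $(3/\nu+1)^D$ states. Solve it exactly by backward induction, allowing only policies that spend at most 1. This restriction does not change the optimum.

The computed value is within $\delta$ of the best true loss of a chunk policy. It is also within $\delta$ of the true loss of the computed policy. By Proposition 3, both the value and that loss are within $O(\delta)$ of $F(1)$. Dividing $\delta$ by an absolute constant proves Theorem 2. ∎

## 7. Removing the horizon: proof of Theorem 1

Assume that some test is needed, so $\mathrm{OPT}\ge c_{\min}:=\min_i c_i$. Choose an integer $h>6$ with $(1-6/h)^{-1}\le1+\varepsilon$, and put
$$R=h^h,\qquad\delta=\frac1{10hR^2},\qquad U_k=c_{\min}R^k\quad(k\in\mathbb Z).$$

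**The algorithm.** Run phases $k=1,2,\dots$ until the state is decisive. Phase $k$ works on the residual instance $I_k$ obtained by substituting all known bits.

1. Apply Theorem 2 to $I_k$ at each horizon $H_j=U_{k-1}h^j$, for $j=0,\dots,h$. Note that $H_h=U_k$.
2. Choose $j\in\{1,\dots,h\}$ minimizing $\hat F(H_j)-\hat F(H_{j-1})$.
3. Run the policy computed for $H_j$. If it stops in a non-decisive state and $H_j\ge c(N)$, test all remaining items. This does not increase its loss.

The algorithm stops no later than the first phase with $U_{k-1}\ge c(N)$. The number of phases is thus polynomial in $|I|$, which gives the claimed running time. The algorithm stops only in a decisive state, so its answer is always correct.

**One phase.** Condition on the history before phase $k$. Let $F_k$ be the function $F$ of $I_k$. Let $w$ be the expected loss of the phase at its horizon $H_j$, and let $q$ be the probability that the phase *fails* to reach a decisive state. Then
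$$qH_j\le w\le F_k(H_j)+\delta U_k.$$
The $h$ differences in step 2 telescope, so the choice of $j$ gives
$$F_k(H_j)-F_k(H_{j-1})\le F_k(U_k)/h+4\delta U_k.$$

Let $C_k$ be the cost of an optimal strategy for $I_k$ on the same input $x$. After a failure we could run that strategy, skipping the items already tested. Set $\mathrm{OPT}(I_{k+1})=0$ after a success. Then
$$
\begin{aligned}
\mathbb E\,\mathrm{OPT}(I_{k+1})&\le\mathbb E[C_k\mathbf 1_{\rm fail}]\\
&\le\mathbb E(C_k-H_{j-1})^++qH_{j-1}\\
&\le\mathrm{OPT}(I_k)-F_k(H_{j-1})+w/h .
\end{aligned}
$$
Combining these three bounds,
$$\Big(1-\frac1h\Big)w\le\mathrm{OPT}(I_k)-\mathbb E\,\mathrm{OPT}(I_{k+1})+\frac{F_k(U_k)}h+5\delta U_k.\tag{11}$$

**Summing over phases.** Let $V$ be the expected sum of the losses of all phases. No phase spends more than its loss, so the algorithm's expected cost lies between OPT and $V$.

Let $E_k$ be the event that phase $k$ is run. For $k\ge2$, this event implies that phase $k-1$ failed and had loss at least $U_{k-2}$. Also $U_{-1}\le\mathrm{OPT}\le V$. Therefore
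$$\sum_{k\ge1}U_{k-2}\Pr[E_k]\le2V.\tag{12}$$

Let $C$ be the cost of an optimal strategy for the original instance. That strategy can also be run on $I_k$, so $F_k(U_k)\le\mathbb E[\min(C,U_k)\mid\text{history}]$. The intervals $(U_{k-2},U_k]$ cover each point at most twice. Hence
$$\sum_k\mathbb E[\mathbf 1_{E_k}F_k(U_k)]\le\sum_k\mathbb E\big(\min(C,U_k)-U_{k-2}\big)^++\sum_kU_{k-2}\Pr[E_k]\le2\,\mathrm{OPT}+2V\le4V.$$

Multiply (11) by $\mathbf 1_{E_k}$, take expectations and sum over $k$. The OPT terms telescope. Using (12) and $U_k=R^2U_{k-2}$,
$$\Big(1-\frac1h\Big)V\le\mathrm{OPT}+\frac{4V}h+10\delta R^2V=\mathrm{OPT}+\frac{5V}h.$$
Thus $V\le\mathrm{OPT}/(1-6/h)\le(1+\varepsilon)\,\mathrm{OPT}$. ∎

## 8. Concluding remarks

Since the exact problem is NP-hard, the factor $1+\varepsilon$ cannot be replaced by 1 unless P = NP. The function $f$ in our proof is a tower of several exponentials, so the algorithm of [5] remains the practical choice. We leave open whether there is a fully polynomial scheme for $B=1$, and whether there is a polynomial-time scheme when $B$ is part of the input.
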